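# Stallings' theorem holds and Dunwoody's theorem fails for pro-$p$ groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated pro-$p$ group has more than one end if and only if it splits over a finite subgroup. For profinite groups without $p$-torsion we prove a version with no finiteness hypothesis. We then construct, for every prime $p$, a finitely presented pro-$p$ group that is not accessible.

## 1. Introduction

Stallings [St] proved that a finitely generated group with more than one end splits over a finite subgroup. Dunwoody [D1] proved that for a finitely presented group the process of splitting terminates. We decide both statements for pro-$p$ groups.

Write $\Lambda_G=\mathbb F_p[\![G]\!]$, with augmentation ideal $I_G$. Following Korenev [K], a pro-$p$ group $G$ has *more than one end* if $H^1(G,\Lambda_G)\ne0$.

A *decomposition* of $G$ expresses $G$ as the fundamental pro-$p$ group of a finite graph of pro-$p$ groups with finite edge groups. It is required to be proper (vertex groups embed in $G$) and reduced (the group of an edge that is not a loop is a proper subgroup of both adjacent vertex groups).

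The group $G$ *splits over a finite subgroup* if it has a decomposition with at least one edge, or equivalently with exactly one. It is *accessible* if the number of edges in its decompositions is bounded [W1]. It is *freely decomposable* if it is a free pro-$p$ product $A\amalg B$ with $A,B\neq1$.

### Previous results

- Herfort and Zalesskii [HZ] decomposed finitely generated virtually free pro-$p$ groups. Weigel and Zalesskii [WZ] proved that finitely generated virtual free pro-$p$ products split over finite subgroups.
- Wilkes [W1] proved that finitely generated pro-$p$ groups whose finite subgroups have bounded order are accessible. He also constructed a finitely generated inaccessible pro-$p$ group.
- Wilkes [W2] and Chatzidakis–Zalesskii [ChZ] proved that a finitely generated pro-$p$ group $G$ is accessible if $H^1(G,\Lambda_G)$ is a finitely generated module. Both papers leave the converse open.
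- Whether finitely presented pro-$p$ groups are accessible is stated as an open problem in [W2], [ChZ] and [CaZ].

Wingberg's preprint [Wi] announced a pro-$p$ Stallings theorem for finitely generated groups, including part (2) of Theorem A below. Its proof has a gap, described in §2. The later literature treats the problem as open: Wilkes [W2] writes that "such a theorem is not known at present". See also the introduction of [WZ].

### New results

**Theorem A.** *Let $G$ be a finitely generated pro-$p$ group.*

1. *$H^1(G,\Lambda_G)\neq0$ if and only if $G$ splits over a finite subgroup.*
2. *The left module $I_G$ is decomposable if and only if $G$ is freely decomposable.*

**Theorem B.** *Let $G$ be any profinite group with no element of order $p$.*

1. *$H^1(G,\Lambda_G)\neq0$ if and only if $G$ acts on a pro-$p$ tree, freely on the edges, so that a Sylow pro-$p$ subgroup fixes no vertex.*
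2. *If $G$ is a countably based pro-$p$ group, then $H^1(G,\Lambda_G)\neq0$ if and only if $G\cong\mathbb Z_p$ or $G$ is freely decomposable.*

**Corollary C.** *For a finitely generated pro-$p$ group $G$ the following are equivalent.*

1. *$G$ is accessible.*
2. *$G$ has a decomposition whose vertex groups have at most one end.*
3. *$H^1(G,\Lambda_G)$ is a finitely generated right $\Lambda_G$-module.*

**Theorem D.** *For every prime $p$ there is a finitely presented pro-$p$ group that is not accessible.*

So all three conditions of Corollary C can fail for a finitely presented group. The construction uses the following embedding theorem. For odd $p$ it follows from work of Camina [C] and Ershov [E]. Our proof also covers $p=2$.

**Theorem E.** *For every prime $p$ there is a finitely presented pro-$p$ group containing every countably based pro-$p$ group.*

To prove Theorems A and B, we integrate a derivation $G\to\Lambda_G$ to an action on a tree. To prove Theorem D, we encode infinitely many relations in finitely many convergent infinite products. Sections 5–6 are independent of Sections 3–4.

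## 2. Conventions and quoted results

Subgroups and submodules of profinite objects are closed, maps are continuous, and tensor products are completed. We put $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. The augmentation is $\varepsilon$, and $\Phi(G)$ is the Frattini subgroup. For background see [RZ] and [R].

If $G$ acts on a group $N$, a *cocycle* is a map $c:G\to N$ with $c(gh)=c(g)\,g(c(h))$. Equivalently, $g\mapsto c(g)g$ is a homomorphism to $N\rtimes G$. A cocycle $D$ with values in a module $M$ is a *derivation*. It is *inner* if $D(g)=(g-1)m$ for some $m\in M$. Derivations correspond to homomorphisms $f:I_G\to M$ via $D(g)=f(g-1)$. By compactness, a derivation $G\to\Lambda_G$ is inner if its image in every finite quotient $\mathbb F_p[G/U]$ is inner.

A *pro-$p$ tree* is a graph with profinite vertex and edge spaces $\mathcal V,\mathcal E$ such that $0\to\mathbb F_p[\![\mathcal E]\!]\to\mathbb F_p[\![\mathcal V]\!]\to\mathbb F_p\to0$ is exact.

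We use the following known facts.

**(F1)** If $H$ acts freely on a profinite space $X$, then $\mathbb F_p[\![X]\!]$ is a product of copies of $\Lambda_H$ [RZ, Ch. 5]. Hence, for $H\le G$, the vanishing of $H^1(H,\Lambda_H)$ implies that of $H^1(H,\Lambda_G)$. If $H$ is finite, both vanish, and the $H$-invariants of $\Lambda_G$ are $\nu_H\Lambda_G$, where $\nu_H=\sum_{h\in H}h$.

**(F2)** A countably based subgroup of $A\amalg B$ that is neither freely decomposable nor isomorphic to $\mathbb Z_p$ is conjugate into $A$ or $B$. This is a consequence of the pro-$p$ Kurosh theorem [Ha], [M]; see [HR] for finitely generated subgroups.

**(F3)** A finitely generated virtually free pro-$p$ group has a decomposition with finite vertex groups [HZ, Theorem 1.1].

**(F4)** A finitely generated pro-$p$ group with a freely decomposable open subgroup splits over a finite subgroup [WZ, Theorem A].

**(F5)** Let $G$ be a finitely generated pro-$p$ group. If $G$ splits over a finite subgroup, then $H^1(G,\Lambda_G)\ne0$. If $H^1(G,\Lambda_G)$ is finitely generated, then $G$ is accessible. In any decomposition the vertex groups are finitely generated, and
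$$\bigoplus_e\nu_{G_e}\Lambda_G\to H^1(G,\Lambda_G)\to\bigoplus_vH^1(G_v,\Lambda_G)$$
is exact. All of this is in [W2].

**(F6)** The Steinberg group $\mathrm{St}_n(R)$ of a finitely presented ring $R$ is finitely presented for $n\ge4$ [KM, Theorem 3].

**The gap in [Wi].** The proof of the Claim in [Wi, Lemma 1.11] deduces the isomorphism type of a quotient module from that of the submodule being factored out. It does not use the hypothesis that the summand $M$ of $I_G$ is not free, and the Claim is false without that hypothesis. Take $p$ odd, $G$ free on $a,b$, and $M=\Lambda_G((a-1)+(b-1)^2)$, with complement $\Lambda_G(b-1)$. The Claim would force $M$ to vanish in $\mathbb F_p[G/E]$, where $E=\langle a\rangle\Phi(G)$. But its generator maps to $(b-1)^2\ne0$. We rely on no result of [Wi].

## 3. Integrating derivations

Let $G$ be a profinite group. Let $N=N(G)$ be the free pro-$p$ group on the profinite space $\{t_g:g\in G\}$, with action $g(t_h)=t_{gh}$.

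Let $V$ be the left module $\Lambda_G$, and write $[g]\in V$ for the element given by $g\in G$. Consider the tensor algebra with its diagonal $G$-action, and its ideals:
$$T=\prod_{m\ge0}V^{\otimes m},\qquad T_n=\prod_{m\ge n}V^{\otimes m}.$$
The Magnus embedding $t_g\mapsto1+[g]$ identifies $N$ equivariantly with a subgroup of $1+T_1$. Put
$$N_n=N\cap(1+T_n),\qquad L_n=N_n/N_{n+1}\subseteq V^{\otimes n}.$$
Then $L_1=V$. All these objects are the inverse limits of the corresponding objects for the finite quotients of $G$.

When $G$ is finite, $L_n$ is the degree $n$ part of the restricted Lie algebra generated by $V$ [L]. It is therefore spanned by elements $w^{p^j}$, where $w$ is an iterated Lie bracket of letters $[g]$.

The degree one component of a cocycle $G\to N$ is a derivation $G\to\Lambda_G$. We call it the *linear part* of the cocycle.

**Theorem 3.1.** *If $G$ has no element of order $p$, then every derivation $G\to\Lambda_G$ is the linear part of a cocycle $G\to N$.*

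We first show that there is no obstruction in the larger group $1+T_1$. This step holds for every $G$.

**Lemma 3.2.** *For $n\ge2$, every cocycle $c:G\to1+T_1/T_n$ lifts to a cocycle $G\to1+T_1/T_{n+1}$.*

*Proof.* Put $W=T_1/T_{n+1}$ and $\overline W=T_1/T_n$. Both are left $T/T_n$-modules. Since $T_1=\mathbb F_p[\![G]\!]\otimes T$, the formula
$$\Psi([h]u)=c(h)[h]u\qquad(h\in G,\ u\in T)$$
defines a continuous linear map $W\to W$. It induces the identity on each $T_m/T_{m+1}$. So it is an automorphism of $W$ and induces one of $\overline W$. The cocycle identity gives
$$\Psi(gw)=c(g)\,g\Psi(w)\qquad(g\in G,\ w\in W).\tag{1}$$

Define $\theta(g)=\Psi^{-1}(c(g)-1)\in\overline W$. By (1),
$$\Psi(\theta(g)+g\theta(h))=c(g)-1+c(g)\,g(c(h)-1)=c(gh)-1.$$
Thus $\theta$ is a derivation. The grading identifies $\overline W$ with a $G$-submodule of $W$, so we may regard $\theta$ as a derivation into $W$.

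Now put $c'(g)=1+\Psi\theta(g)\in1+W$. This lifts $c$. Left multiplications by $c(g)$ and $c'(g)$ agree on $W$, so (1) gives
$$c'(gh)=c'(g)+c(g)\,g\Psi\theta(h)=c'(g)\,g(c'(h)).\qquad\square$$

**Lemma 3.3.** *If $G$ has no element of order $p$, then $L_n$ is a direct summand of the $G$-module $V^{\otimes n}$.*

*Proof.* Let $Y=G^n/\mathrm{Sym}(n)$ be the profinite space of unordered $n$-tuples. Let $\mathcal A$ be the ring of continuous functions $Y\to\mathbb F_p$. It acts by pointwise multiplication on $V^{\otimes n}=\mathbb F_p[\![G^n]\!]$.

This action preserves $L_n$. Indeed, for finite $G$ each spanning element $w^{p^j}$ is a combination of words with the same multiset of letters, so $\mathcal A$ acts on it by scalars. The general case follows by passing to the limit. Thus $M=V^{\otimes n}/L_n$ is an $\mathcal A$-module, and $g(fm)=(gf)(gm)$.

We show that $M$ is projective over $\Lambda_G$. It suffices to prove that
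$$\mathrm{Ext}^1_{\Lambda_G}(M,S)=H^1(G,\mathrm{Hom}_{\mathbb F_p}(M,S))$$
vanishes for every finite $\Lambda_G$-module $S$. The module $\mathrm{Hom}(M,S)$ is discrete. Restriction to a Sylow pro-$p$ subgroup $P$ is injective, so we may work with $P$.

The stabilizer in $P$ of a point of $Y$ acts freely on a nonempty finite subset of $G$, so it is finite. Since $P$ is torsion-free, it acts freely on $Y$.

Let $U$ be open and normal in $P$. The finite group $P/U$ acts freely on the profinite space $U\backslash Y$, so it has a clopen fundamental domain. Let $f\in\mathcal A$ be the characteristic function of the preimage of this domain. Its translates under $P/U$ are orthogonal idempotents with sum $1$. Therefore
$$M=\bigoplus_{g\in P/U}g(fM),$$
and $\mathrm{Hom}(M,S)$ is induced from the $U$-module $\mathrm{Hom}(fM,S)$. By Shapiro's lemma, the restriction
$$H^1(P,\mathrm{Hom}(M,S))\to H^1(U,\mathrm{Hom}(M,S))$$
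is injective. But every class with discrete coefficients restricts to zero on some such $U$. Hence $H^1(P,\mathrm{Hom}(M,S))=0$. $\square$

*Proof of Theorem 3.1.* A derivation is a cocycle into $N/N_2=V$. Since $N=\varprojlim N/N_n$, it suffices to lift any cocycle $c:G\to N/N_n$, $n\geq 2$, to $N/N_{n+1}$.

By Lemma 3.2, $c$ lifts to a cocycle $c'$ with values in the preimage $E$ of $N/N_n$ in $1+T_1/T_{n+1}$. Write $V^{\otimes n}=L_n\oplus C$ as in Lemma 3.3. The subgroup $1+V^{\otimes n}$ is central and meets $N/N_{n+1}$ in $1+L_n$. Hence
$$E=(N/N_{n+1})\times(1+C),$$
and both factors are $G$-invariant. Projecting $c'$ to the first factor gives the required lift. $\square$

When $G$ is pro-$p$, the universal properties give $N\rtimes G=G\amalg\langle t_1\rangle$, where $\langle t_1\rangle\cong\mathbb Z_p$.

**Lemma 3.4.** *Let $G$ be a countably based pro-$p$ group.*

1. *If some cocycle $c:G\to N$ has non-inner linear part, then $G\cong\mathbb Z_p$ or $G$ is freely decomposable.*
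2. *If $G$ is freely decomposable, there is a cocycle $G\to N$ whose linear part is non-inner even after projection to $\mathbb F_p[G/\Phi(G)]$.*

*Proof.* (1) The map $\sigma(g)=c(g)g$ embeds $G$ in $G\amalg\langle t_1\rangle$, and $\sigma(G)\cap N=1$. If the conclusion fails, (F2) gives $\sigma(G)\le wGw^{-1}$ for some $w\in N$. Then $c(g)=w\,g(w)^{-1}$, whose linear part is inner.

(2) Let $G=A\amalg B$. The homomorphism given by $a\mapsto a$ on $A$ and $b\mapsto t_1bt_1^{-1}$ on $B$ defines a cocycle. Its linear part satisfies $D(a)=0$ and $D(b)=1-b$.

Suppose $D(g)=(g-1)\lambda$ in $\mathbb F_p[G/\Phi(G)]$. Then $\lambda$ is $A$-invariant and $\lambda+1$ is $B$-invariant. Both $A$ and $B$ have nontrivial image in $G/\Phi(G)$. Hence $\varepsilon(\lambda)=\varepsilon(\lambda+1)=0$, which is impossible. $\square$

*Proof of Theorem B.* Part (2) follows from Theorem 3.1, Lemma 3.4 and $H^1(\mathbb Z_p,\Lambda_{\mathbb Z_p})=\mathbb F_p$.

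For (1), consider the Cayley graph of $N$. Its vertex space is $N$, and $(w,h)\in N\times G$ is an edge from $w$ to $wt_h$. It is a pro-$p$ tree because $I_N$ is the free $\Lambda_N$-module on the space $\{t_h-1\}$.

Let $D$ be a non-inner derivation, and let $c$ be a cocycle with linear part $D$. Then $G$ acts on this tree by
$$g\cdot w=c(g)g(w),\qquad g\cdot(w,h)=(c(g)g(w),\,gh).$$
The action is free on edges. If a Sylow subgroup $P$ fixed a vertex $w$, then $c(g)=w\,g(w)^{-1}$ on $P$, so $D|_P$ would be inner. Then $D$ would be inner in every $\mathbb F_p[G/U]$, and hence inner, a contradiction.

Conversely, suppose $H^1(G,\Lambda_G)=0$ and $G$ acts on a pro-$p$ tree, freely on $\mathcal E$. By (F1), $H^1(G,\mathbb F_p[\![\mathcal E]\!])=0$. So $\mathbb F_p[\![\mathcal V]\!]$ contains an invariant element of augmentation $1$. The pro-$p$ group $P$ therefore has a fixed point in every finite $P$-quotient of $\mathcal V$. By compactness it has one in $\mathcal V$. $\square$

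## 4. Groups with torsion

We pass to virtually free quotients and take a limit, a strategy also used in [WZ]. Here Theorem B supplies the quotients.

**Lemma 4.1.** *Suppose $G$ has a decomposition with finite vertex groups and nontrivial edge groups. Then $I=I_G$ is indecomposable.*

*Proof.* Let $\pi$ be an idempotent endomorphism of $I$, and put $D(g)=\pi(g-1)$. Let $G$ act affinely on $\Lambda_G$ by $g*\lambda=g\lambda-D(g)$. By (F1), each vertex group $G_v$ fixes a point $\lambda_v$. That is, $D(g)=(g-1)\lambda_v$ on $G_v$.

Choose a maximal subtree. For an edge $e$ from $v$ to $w$, let $s_e$ be its stable letter, so that $G_e\le G_v\cap s_eG_ws_e^{-1}$, with $s_e=1$ on the subtree. Both $\lambda_v$ and $s_e*\lambda_w$ are fixed by $G_e$. Their difference is invariant under left multiplication by $G_e$. Since $G_e\ne1$, this gives
$$\lambda_v-s_e\lambda_w+D(s_e)\in\nu_{G_e}\Lambda_G\subseteq J:=I^2+\sum_u I_{G_u},\tag{2}$$
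where $u$ runs over the vertices.

Taking augmentations shows that $\alpha=\varepsilon(\lambda_v)$ is independent of $v$. Hence $D(g)\equiv\alpha(g-1)\pmod{I^2}$ on every vertex group.

Applying (2) to the edges of the subtree shows that all $\lambda_v$ are congruent modulo $J$. Applying it to the other edges then gives $D(s_e)\equiv\alpha(s_e-1)\pmod J$.

Thus $\pi-\alpha$ maps $I$ into $J$ and $J$ into $I^2$. The idempotent induced on $I/I^2$ has a single eigenvalue, so it is $0$ or $1$. By Nakayama's lemma, so is $\pi$. $\square$

*Proof of Theorem A(2).* If $G=A\amalg B$, the derivation equal to $0$ on $A$ and to $b-1$ on $B$ defines a nontrivial idempotent endomorphism of $I_G$.

Conversely, let $\pi\ne0,1$ be an idempotent endomorphism of $I_G$. It induces a nontrivial idempotent on $I_G/I_G^2\cong G/\Phi(G)$. In particular $G$ is not procyclic. Fix an open normal subgroup $U$ of $G$ contained in $\Phi(G)$.

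*Step 1: a virtually free quotient.* For $S\trianglelefteq G$, let $J_S=\ker(\Lambda_G\to\Lambda_{G/S})$. This is the left ideal generated by $S-1$. Call $S$ *stable* if $\pi(J_S)\subseteq J_S$. Equivalently, the derivation $g\mapsto\pi(g-1)\bmod J_S$ vanishes on $S$.

A subgroup generated by stable subgroups is stable. So there is a largest stable subgroup $S\le U$. Put $\overline G=G/S$. Then $\pi$ induces an idempotent $\overline\pi$ on $I_{\overline G}$, which is nontrivial since $S\le\Phi(G)$. We claim:
$$\text{if }H\le U/S\text{ and }H^1(H,\Lambda_H)=0,\text{ then }H=1.\tag{3}$$

Let $S'/S$ be the normal closure of $H$ in $\overline G$, so that $S'\le U$. By (F1), on each conjugate of $H$ we have $\overline\pi(h-1)=(h-1)\lambda$ for some $\lambda$. This vanishes in $\Lambda_{G/S'}$. The zero set of a derivation is a closed subgroup, so $S'$ is stable. Maximality gives $S'=S$, proving (3).

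Applied to finite subgroups, (3) shows that $U/S$ is torsion-free. It is finitely generated, and the minimal number of generators is additive under $\amalg$. So $U/S$ is a free product of finitely many freely indecomposable groups. By Theorem B(2) and (3), each nontrivial factor is $\mathbb Z_p$. Hence $U/S$ is free and $\overline G$ is virtually free.

*Step 2: $\overline G$ is freely decomposable.* By (F3) and Lemma 4.1, $\overline G$ has a decomposition with a trivial edge group. If this edge separates the graph, both sides have nontrivial fundamental group because the decomposition is reduced. Otherwise $\overline G=H\amalg\mathbb Z_p$, and $H\neq1$ because $\overline G$ is not procyclic.

*Step 3: the limit.* Let $Z_U$ be the set of cocycles $G\to N(G/U)$ whose linear part is non-inner after projection to $\mathbb F_p[G/\Phi(G)]$. It is nonempty: apply Lemma 3.4(2) to $\overline G$ and compose with $N(\overline G)\to N(G/U)$.

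Evaluation on $d$ generators of $G$ identifies the set of all cocycles with a closed subset of $N(G/U)^d$. The condition defining $Z_U$ depends only on a finite quotient of this space. So $Z_U$ is compact.

As $U$ varies, the sets $Z_U$ form an inverse system. An element of $\varprojlim Z_U$ is a cocycle $G\to N(G)$ with non-inner linear part. By Lemma 3.4(1), $G$ is freely decomposable. $\square$

*Proof of Theorem A(1).* One direction is in (F5). For the other, we begin as in [Wi, Proposition 1.4].

Let $D:G\to\Lambda_G$ be non-inner. Choose an open normal subgroup $U$ such that $D$ remains non-inner in $\mathbb F_p[G/U]$. Let $\mathrm{pr}:\Lambda_G\to\Lambda_U$ be the projection that kills the cosets other than $U$. Then $D'=\mathrm{pr}\circ D|_U$ is a derivation. The character $\varepsilon D'$ is the image of the class of $D$ under the Shapiro isomorphism
$$H^1(G,\mathbb F_p[G/U])\cong H^1(U,\mathbb F_p),$$
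so it is nonzero. Since $\Lambda_U$ is local, the map $I_U\to\Lambda_U$ associated with $D'$ is onto. Hence $I_U\cong\Lambda_U\oplus M$ for some $M$.

If $M\ne0$, then $U$ is freely decomposable by part (2), and (F4) applies. If $M=0$, then $U$ is procyclic and infinite. In this case the decomposition of $G$ given by (F3) has an edge, since $G$ is infinite. $\square$

*Proof of Corollary C.* The implications (2)⇒(3)⇒(1) follow from (F1) and (F5).

Suppose every decomposition of $G$ has at most $n$ edges. For each decomposition, list the orders of its edge groups in nondecreasing order, padded with $\infty$ to length $n$. Choose a decomposition with lexicographically least list and, subject to that, with fewest vertices.

Suppose a vertex group has more than one end. By Theorem A it has a one-edge decomposition, with finite edge group $C$. The adjacent edge groups are finite, so they are conjugate into vertex groups of this splitting. We can therefore refine the decomposition of $G$ by a new edge with group $C$, and then collapse edges to make it reduced.

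If the splitting is an amalgam, every collapsed edge has group of order greater than $|C|$, so the list decreases. If it is an HNN extension, at most one edge is collapsed, and its group has order at least $|C|$. Then either the list decreases, or it is unchanged and the number of vertices drops. Each case contradicts our choice. This proves (1)⇒(2). $\square$

## 5. A universal finitely presented pro-$p$ group

Let $\mathrm{UT}_n$ be the upper unitriangular group over $\mathbb F_p$. It has the standard presentation on the generators $u_{ij}=1+E_{ij}$, $i<j$, with relations
$$u_{ij}^p=1,\qquad[u_{ij},u_{jk}]=u_{ik},\qquad[u_{ij},u_{kl}]=1\quad(j\ne k,\ i\ne l).$$
The next lemma is a form of a result of Biss and Dasgupta [BD]. We include a proof.

**Lemma 5.1.** *Let $n\ge4$, and let $g_1,\dots,g_{n-1}$ be elements of a group with $[g_i,g_j]=1$ for $|i-j|\ge2$. Suppose every three consecutive $g_i$ are the images of $u_{12},u_{23},u_{34}$ under a homomorphism from $\mathrm{UT}_4$. Then $u_{i,i+1}\mapsto g_i$ extends to a homomorphism from $\mathrm{UT}_n$.*

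*Proof.* Use induction, with $n\ge5$. The two copies of $\mathrm{UT}_{n-1}$ give elements $g_{ij}$ for $(i,j)\ne(1,n)$. They satisfy all the relations that do not involve both indices $1$ and $n$.

First, $g_{1j}$ commutes with $g_{kn}$ for distinct $j,k\in\{2,\dots,n-1\}$. For $j<k$ this follows from the hypothesis. For $j>k>2$, use $g_{1j}=[g_{12},g_{2j}]$. For $k<j<n-1$, use $g_{kn}=[g_{k,n-1},g_{n-1,n}]$. For $(j,k)=(n-1,2)$, use $g_{1,n-1}=[g_{13},g_{3,n-1}]$ and the preceding case.

Next, for $1<j<k<n$,
$$g_{1k}^{\,g_{kn}}=[g_{1j},g_{jk}]^{g_{kn}}=[g_{1j},g_{jk}g_{jn}]=[g_{1j},g_{jn}]\,g_{1k}.$$
Since $g_{1k}$ commutes with $g_{1j}$ and $g_{jn}$, we get $[g_{1k},g_{kn}]=[g_{1j},g_{jn}]$. Call this common value $g_{1n}$.

Choosing $j\notin\{i,i+1\}$ shows that $g_i$ commutes with $g_{1n}$. Finally $g_{1n}^p=[g_{12}^p,g_{2n}]=1$. $\square$

*Proof of Theorem E.* Consider the following graded version of Jacobson's algebra of a one-sided inverse:
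$$R=\mathbb F_p\langle s,t,e\mid st\text{ is central},\ et=0,\ se=0\rangle,$$
with generators of degree one. It is a finitely presented ring. For $1\le i<j$ put
$$x_i=t^ies^{i+1},\qquad x_{ij}=x_ix_{i+1}\cdots x_{j-1}.$$
The relations give $x_ix_j=0$ unless $j=i+1$. Hence $x_{ij}x_{kl}$ equals $x_{il}$ if $j=k$, and is zero otherwise.

The algebra acts on the vector space with basis $f_0,f_1,\dots$ by $tf_k=f_{k+1}$, $sf_k=f_{k-1}$ and $ef_k=\delta_{k0}f_0$, where $f_{-1}=0$. Here $x_{ij}$ acts as the matrix unit $E_{ij}$. So the $x_{ij}$ are linearly independent. They are homogeneous, with finitely many in each degree.

The group $\mathrm{St}_4(R)$ has generators $X_{\mu\nu}(r)$ for distinct $\mu,\nu\in\mathbb Z/4$ and $r\in R$. Its relations say that $X_{\mu\nu}$ is additive and that
$$[X_{\mu\nu}(r),X_{\nu\lambda}(r')]=X_{\mu\lambda}(rr')\quad(\mu\ne\lambda),$$
$$[X_{\mu\nu}(r),X_{\kappa\lambda}(r')]=1\quad(\nu\ne\kappa,\ \mu\ne\lambda).$$
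Let $\Gamma$ be the kernel of the map $\mathrm{St}_4(R)\to\mathrm{SL}_4(\mathbb F_p)$ induced by killing $s,t,e$. It has finite index, so it is finitely presented by (F6). Its pro-$p$ completion $Q$ is a finitely presented pro-$p$ group.

Put $g_i=X_{i,i+1}(x_i)\in\Gamma$, reading the subscripts of $X$ modulo $4$. If $r$ is a monomial of degree $m\geq 1$, induction shows that $X_{\mu\nu}(r)$ lies in the $m$th term of the lower central series of $\Gamma$. Hence $g_i\to1$ in $Q$.

For $|i-j|\ge2$, the elements $g_i,g_j$ commute because $x_ix_j=x_jx_i=0$. For each $i$, the elements $X_{kl}(x_{kl})$ with $i\le k<l\le i+3$ satisfy the relations of $\mathrm{UT}_4$.

Realize $\prod_{n\ge4}\mathrm{UT}_n$ as a group of infinite block diagonal matrices. Lemma 5.1, the commutation of distinct blocks, and $g_i\to1$ give a continuous homomorphism
$$\psi:\prod_{n\ge4}\mathrm{UT}_n\to Q,\qquad u_{i,i+1}\mapsto g_i.$$

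Let $\widehat R_+$ be the product of the homogeneous components of $R$ of positive degree. The natural map from $\Gamma$ to the pro-$p$ group $1+M_4(\widehat R_+)$ extends to $Q$. Its composite with $\psi$ is
$$1+\sum m_{ij}E_{ij}\longmapsto1+\sum m_{ij}x_{ij}E_{i\bmod4,\ j\bmod4},$$
since this formula defines a continuous homomorphism with the same values on generators. It is injective by the properties of the $x_{ij}$. Thus $\psi$ is injective.

Finally, every countably based pro-$p$ group embeds in a countable product of finite $p$-groups, and hence in $\prod_{n\geq 4}\mathrm{UT}_n$. $\square$

## 6. A finitely presented inaccessible pro-$p$ group

As in the examples of Dunwoody [D2] and Wilkes [W1], our decompositions will be longer and longer segments of groups. The new task is to make all their edge groups finite using finitely many relations.

### 6.1. An auxiliary group

**Proposition 6.1.** *There is a finitely presented pro-$p$ group $Q$ with elements $a_i,b_i,z_i$ $(i\ge0)$ and $v_{i,l}$ $(i\ge1,\ 1\le l\le6)$ having the following properties.*

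- **(Q1)** *The group $P_i=\langle a_i,b_i,z_i\rangle$ is $\mathrm{UT}_3\times C_p$, with $a_i=u_{12}$, $b_i=u_{23}$, and $z_i$ generating $C_p$. The $P_i$ generate their direct product $\prod_iP_i$.*
- **(Q2)** *$v_{i,l}\to1$ as $i\to\infty$.*
- **(Q3)** *$z_k$ commutes with $v_{i,l}$ whenever $k\ne i-1$.*
- **(Q4)** *For each $i\ge1$, the subgroup generated by the six elements $v_{i,l}^{\,z_{i-1}}v_{i,l}^{-1}$ contains $P_j$ for all $j\ge i$.*

*Proof.* By Theorem E it suffices to find such elements in a countably based pro-$p$ group.

Let $\Omega$ be a product of copies of $\mathbb F_p$, with coordinates ordered as
$$\omega_0,\alpha_0,\beta_0,\xi_0,\ \omega_1,\alpha_1,\beta_1,\xi_1,\ \dots$$
Let $\mathcal T$ be the group of permutations of $\Omega$, acting on the right, that add to each coordinate a function of the preceding coordinates. It is the inverse limit of the iterated wreath products of $C_p$, so it is a countably based pro-$p$ group. Define elements that each change one coordinate:
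$$\tau_i:\omega_i\mapsto\omega_i+1,\qquad a_i:\alpha_i\mapsto\alpha_i+1,$$
$$b_i:\beta_i\mapsto\beta_i+\alpha_i,\qquad z_i:\xi_i\mapsto\xi_i+1.$$
Then (Q1) holds.

Let $\kappa$ be a coordinate. Suppose $g\in\mathcal T$ satisfies $g^p=1$ and changes only coordinates after $\kappa$. Define $g\langle\kappa\rangle\in\mathcal T$ by $x\mapsto x\,g^{\kappa(x)}$. Its $p$th power is trivial, and the definition gives two rules.

- If $h$ commutes with $g$ and does not change $\kappa$, then $h$ commutes with $g\langle\kappa\rangle$.
- If the translation $\sigma:\kappa\mapsto\kappa+1$ commutes with $g$, then $g\langle\kappa\rangle^\sigma=g^{-1}\cdot g\langle\kappa\rangle$.

For $i\ge1$, let $h_{i,1},\dots,h_{i,6}$ be
$$\tau_i,\quad\prod_{\substack{j\ge i\\ j\text{ even}}}\tau_{j+1}\langle\omega_j\rangle,\quad\prod_{\substack{j\ge i\\ j\text{ odd}}}\tau_{j+1}\langle\omega_j\rangle,\quad\prod_{j\ge i}a_j\langle\omega_j\rangle,\quad\prod_{j\ge i}b_j\langle\omega_j\rangle,\quad\prod_{j\ge i}z_j\langle\omega_j\rangle.$$
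In each product the factors involve disjoint sets of coordinates, so $h_{i,l}^p=1$. None of the added functions depends on a $\xi$-coordinate, so $h_{i,l}$ commutes with every $z_k$.

Conjugation by $\tau_j$ changes only the factor indexed by $j$ in any of these products. The second rule, applied to $h_{i,2}$ and $h_{i,3}$, shows inductively that $\langle h_{i,1},\dots,h_{i,6}\rangle$ contains $\tau_j$ for all $j\ge i$. Applied to the last three products, it shows that this group contains $a_j,b_j,z_j$ for all $j\ge i$.

Put $v_{i,l}=h_{i,l}\langle\xi_{i-1}\rangle$. This changes only coordinates of index at least $i$, which gives (Q2). The first rule gives (Q3). The second gives $v_{i,l}^{\,z_{i-1}}v_{i,l}^{-1}=h_{i,l}^{-1}$, and hence (Q4). $\square$

### 6.2. The presentation

Let $c_i=[a_i,b_i]$, a central element of order $p$ in $P_i$. In $F=Q\amalg\langle y\rangle$, where $\langle y\rangle\cong\mathbb Z_p$, define
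$$y_1=y,\qquad y_{i+1}=c_{i+1}^{\,y_i},\qquad d_{i,e,k}=[e_i,y_i^k].$$
Here $i\ge1$, $1\le k\le p-1$, and $e$ is one of the letters $a,b,z$. For $1\le l\le6$ put
$$\rho_{e,k,l}=\prod_{i=1}^\infty\,[d_{i,e,k},v_{i,l}].$$
By (Q2), every open normal subgroup of $F$ contains almost all the factors. So the product, taken in increasing order of $i$, converges. Define
$$G=F\big/\big\langle\!\big\langle\,y^p,\ [y,z_0],\ \rho_{e,k,l}\,\big\rangle\!\big\rangle.$$
This adds one generator and $2+18(p-1)$ relations to a presentation of $Q$. Thus **$G$ is finitely presented**. We keep the same notation for images in $G$. Note that $y_i^p=1$ in $G$ for all $i$.

### 6.3. Consequences of the relations

For $i\ge1$, let $D_i\le G$ be generated by the elements $d_{i,e,k}$, and let $W_i=\langle P_i,D_i\rangle$. Put $W_0=\langle z_0\rangle$. By (Q1), the relation $[y,z_0]=1$ and induction, $W_0$ commutes with $P_j$ and $y_j$ for all $j\ge1$.

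For $i\geq 1$, consider the statement
$$(R_i):\qquad D_i\text{ commutes with }P_j\text{ for every }j\ge i.$$

**Lemma 6.2.** *Suppose $(R_i)$ holds. Then $W_i$ is finite, $y_i$ commutes with $c_i$, and $W_i$ commutes with $P_j$ and $y_j$ for every $j>i$.*

*Proof.* Read $k$ modulo $p$, with $d_{i,e,0}=1$. We have
$$e_i^{\,y_i^k}=e_i\,d_{i,e,k},\qquad d_{i,e,k}^{\,y_i}=d_{i,e,1}^{-1}\,d_{i,e,k+1}.$$
So $W_i$ is generated by the conjugates $P_i^{y_i^k}$, and $y_i$ normalizes both $W_i$ and $D_i$. Since $D_i$ commutes with $P_i$, it commutes with all these conjugates. Thus $D_i$ is central in $W_i$.

The first formula now gives $d_{i,e,k}^p=1$. Hence $D_i$ and $W_i=P_iD_i$ are finite. Centrality also gives
$$c_i^{\,y_i}=[a_id_{i,a,1},\,b_id_{i,b,1}]=c_i.$$

By $(R_i)$ and (Q1), $W_i$ commutes with $P_j$ for $j>i$. In particular it commutes with $c_{i+1}$. Being normalized by $y_i$, it also commutes with $y_{i+1}=c_{i+1}^{y_i}$. The recursion defining $y_j$ then gives the claim for all $j>i$. $\square$

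**Proposition 6.3.** *$(R_n)$ holds for every $n\ge1$.*

*Proof.* Assume $(R_i)$ for $1\le i<n$, and put $\zeta=z_{n-1}$.

We first check that $\zeta$ commutes with every $D_i$. For $i<n$ this is part of $(R_i)$. For $i\ge n$, the element $\zeta\in W_{n-1}$ commutes with $P_i$ and $y_i$, by Lemma 6.2 or the remark on $W_0$. Hence it commutes with $D_i$.

By (Q3), conjugation by $\zeta$ therefore fixes every factor of $\rho_{e,k,l}$ except possibly the $n$th. Compare the equations $\rho_{e,k,l}=1$ and $\rho_{e,k,l}^\zeta=1$, and cancel the common initial and final parts. Writing $d=d_{n,e,k}$ and $v=v_{n,l}$, we obtain
$$[d,v]=[d,v^\zeta].$$
This says that $v^\zeta v^{-1}$ commutes with $d$. It holds for all $e,k,l$, so (Q4) gives $(R_n)$. $\square$

The next lemma shows that the relations do not collapse the construction.

**Lemma 6.4.** *For every $i\ge1$, the elements $y_i$ and $c_{i+1}$ do not commute in $G$.*

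*Proof.* We must show that $y_n\ne c_n$ for each $n\ge2$. Fix $n$.

Let $\mathrm{UT}_3$ act on the right on $\mathbb F_p^3$, with standard basis $f_1,f_2,f_3$. Then $f_3$ is fixed and $f_1(u_{13}-1)=f_3$. Let $P=\prod_jP_j$ act on
$$S_0=\bigotimes_{j=2}^n\mathbb F_p^3.$$
Here $\langle a_j,b_j\rangle$ acts on the factor indexed by $j$ for $2\le j\le n$. All $z_j$ and all other $P_j$ act trivially.

Choose an open normal subgroup $U$ of $Q$ such that $U\cap P$ acts trivially. Inducing from $PU/U$ to $Q/U$ gives a finite right $Q$-module $S$ containing $S_0$ as a $P$-submodule.

Put $w_1=f_1^{\otimes(n-1)}$ and $w_{i+1}=w_i(1-c_{i+1})$. Then
$$w_i=\pm f_3^{\otimes(i-1)}\otimes f_1^{\otimes(n-i)}\quad(i\le n),\qquad w_i=0\quad(i>n).$$
In particular, $w_i$ is fixed by $P_0,\dots,P_i$.

Map $F$ to $S\rtimes Q$ by the identity on $Q$ and by $y\mapsto c_1w_1$. By induction $y_i\mapsto c_iw_i$, because
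$$c_{i+1}^{\,c_iw_i}=c_{i+1}^{\,w_i}=c_{i+1}w_{i+1}.$$
The element $c_iw_i$ commutes with $P_i$. So every $d_{i,e,k}$ maps to $1$, and hence so does every $\rho_{e,k,l}$. Also $c_1w_1$ has order $p$ and commutes with $z_0$. The map therefore factors through $G$. It separates $y_n$ from $c_n$, since $w_n\ne0$. $\square$

### 6.4. The decompositions

For $n\ge1$ define subgroups of $G$ by
$$\begin{aligned}
K_n&=\langle W_0,\dots,W_{n-1},\,c_n,\,y_n\rangle,\\
M_n&=\langle W_0,\dots,W_n,\,y_n,\,c_{n+1}\rangle,\\
B_n&=\langle Q,\,W_0,\dots,W_{n-1},\,y_n\rangle.
\end{aligned}$$
Then $K_n,K_{n+1}\le M_n$ and $K_n\le B_n$.

Recall that $W_j\le\langle P_j,y_j\rangle$ for $j\ge1$. By Lemma 6.2 and Proposition 6.3, the groups $W_0,\dots,W_{n-1},\langle c_n\rangle,\langle y_n\rangle$ are finite and commute pairwise. So **$K_n$ is finite, and $c_n$ and $y_n$ are central in it**.

**Proposition 6.5.** *For every $n\ge2$, the inclusions give a decomposition*
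$$G=M_1\amalg_{K_2}M_2\amalg_{K_3}\cdots\amalg_{K_{n-1}}M_{n-1}\amalg_{K_n}B_n.$$

*Proof.* Let $\Pi$ be the fundamental pro-$p$ group of this segment of groups. Let $\iota_1,\dots,\iota_n$ be the canonical maps from its vertex groups to $\Pi$. We construct an inverse to the natural map $\Pi\to G$.

For $j<n$, the groups $W_0,\dots,W_j$ and the element $c_{j+1}$ lie in each of $K_{j+1},\dots,K_n$. Hence
$$\iota_j=\iota_n\quad\text{on }W_0,\dots,W_j\text{ and on }c_{j+1}.\tag{4}$$

Define $\varphi:F\to\Pi$ by $\varphi|_Q=\iota_n|_Q$ and $\varphi(y)=\iota_1(y_1)$. If $j<n$ and $\varphi(y_j)=\iota_j(y_j)$, then (4) gives
$$\varphi(y_{j+1})=\iota_j(c_{j+1}^{\,y_j})=\iota_{j+1}(y_{j+1}).$$
So $\varphi(y_j)=\iota_j(y_j)$ for $j\le n$. For $j\ge n$ we have $y_j\in B_n$, and the recursion gives $\varphi(y_j)=\iota_n(y_j)$. Using (4) again, we obtain
$$\varphi(d_{j,e,k})=\iota_n(d_{j,e,k})\quad\text{for all }j\ge1.$$

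In $G$, all the elements $d_{j,e,k}$ and $v_{j,l}$ lie in $B_n$, so the relations $\rho_{e,k,l}=1$ hold inside $B_n$. By continuity, $\varphi$ kills each $\rho_{e,k,l}$. It also kills $y^p$ and $[y,z_0]$, since these relations hold in $M_1$.

Thus $\varphi$ factors through $G$. The formulas above show that it agrees with each $\iota_j$ on the generators of the $j$th vertex group. The vertex groups generate both $G$ and $\Pi$, so $\varphi$ is the required inverse. The graph of groups is proper, because its vertex groups are subgroups of $G$.

It remains to check that it is reduced. The groups $M_j$ and $B_j$ contain $y_j$ and $c_{j+1}$, which do not commute by Lemma 6.4. Since $y_j$ is central in $K_j$, we have $K_j\ne M_j$ and $K_j\ne B_j$. Since $c_{j+1}$ is central in $K_{j+1}$, we have $K_{j+1}\ne M_j$. $\square$

The finitely presented group $G$ therefore has decompositions with arbitrarily many edges. This proves Theorem D. $\blacksquare$
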